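\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{paving}{The Paving Theorem}
\newtheorem*{oy}{Oblomkov and Yun's Theorem}
\newtheorem*{yun}{Yun's Theorem}
\newtheorem*{stokes}{The Malgrange--Sibuya Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}
\newtheorem*{assertions}{Assertions}
\newtheorem*{status}{Status}
\newtheorem*{problem}{Open Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gh}{\hat{\mathfrak{g}}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\A}{\mathcal{A}}
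\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Park}{{\sf Park}}
\newcommand{\Cat}{{\sf Cat}}
\newcommand{\Spr}{{\sf Sp}}
\newcommand{\shi}{{\sf shi}}
\newcommand{\ish}{{\sf ish}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\title{Parking Varieties and Diagonal Harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shi arrangement, Sommers' simplex, diagonal harmonics, $q,t$-Catalan numbers, rational Cherednik algebra, Stokes matrices, Khovanov--Rozansky homology}

\begin{document}

\begin{abstract}
In 2020, Galashin and Lam found the rational $q,t$-Catalan numbers in the mixed Hodge structure of a positroid variety. Their proof rests on recursions that are special to type $A$. We prove the corresponding theorem for every Weyl group and every $p$ coprime to the Coxeter number $h$, by a single argument. The {\sf parking variety} consists of $p$ points of a Steinberg section and a Borel subgroup whose unipotent radical contains their product. We show that its cohomology, bigraded by degree and weight, is the associated graded of the finite-dimensional simple module of the rational Cherednik algebra at $p/h$. Its Betti numbers count the alcoves of Sommers' simplex by a $\shi$ statistic, and for $p=h+1$ its homology is Gordon's ring of diagonal coinvariants. Together with a theorem of Trinh, this determines the Khovanov--Rozansky homology of the $p$th power of a Coxeter braid in all Weyl types.
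\end{abstract}

\maketitle

\section{Introduction}
We attach three objects to a Weyl group: a module, a simplex and a variety. The first two are known to be closely related, and our purpose is to tie them to the third.

\subsection{Diagonal Coinvariants}
Let $\Phi$ be an irreducible crystallographic root system of rank $n$, with Weyl group $W$, Coxeter number $h$, exponents $m_1,\ldots,m_n$, and $N=nh/2$ positive roots. Let $Q^\vee$ be the coroot lattice, let $V=Q^\vee\otimes\C$, and let $\rho^\vee$ be half the sum of the positive coroots. We fix an integer $p>1$ coprime to $h$ and put
\begin{equation*}
\nu=p/h,\qquad d=(p-1)n/2,\qquad [p]_q=1+q+\cdots+q^{p-1}.
\end{equation*}

The {\sf rational Cherednik algebra} is the algebra of operators on $\operatorname{Sym}(V)$ generated by $W$, the multiplications $y_v$ for $v\in V$, and the Dunkl operators
\begin{equation}\label{eq:dunkl}
x_\xi=\partial_\xi-\nu\sum_{\alpha>0}\frac{\langle\xi,\alpha^\vee\rangle}{y_{\alpha^\vee}}(1-s_\alpha),\qquad \xi\in V^*.
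\end{equation}
It has a unique simple module $L_p$ generated by a $W$-invariant vector that is killed by every $y_v$. This module is graded by degree in $x$, say $L_p=\bigoplus_a L_{p,a}$, and it is known \cite{BEG,rouquier,gordongriffeth} that
\begin{equation}\label{eq:char}
\sum_a \tr(w,L_{p,a})\,q^a=\frac{\det(1-q^pw)}{\det(1-qw)}\qquad (w\in W).
\end{equation}
In particular $\dim L_p=p^n$. In dual orthonormal bases, the elements $\be=\frac12\sum x_i^2$, $\bff=-\frac12\sum y_i^2$ and $\bh=[\be,\bff]$ form an $\mathfrak{sl}_2$-triple commuting with $W$. Under this triple each pair $x_i,y_i$ spans a standard representation, and $\bh$ acts on $L_{p,a}$ by $a-d$.

When $p=h+1$ the sign representation occurs exactly once in $L_p$. Filter $L_p$ by applying polynomials of bounded total degree in $x,y$ to a sign vector. Gordon \cite{gordon} showed that the associated graded module, twisted by sign, is a bigraded quotient $R_W$ of the ring of diagonal coinvariants. We call it {\sf Gordon's ring}. In type $A$ it is the whole ring \cite{haiman}. The Hilbert series of its sign component is the $q,t$-Catalan number of $W$ in the sense of \cite{gordongriffeth}.

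\subsection{Sommers' Simplex}
An {\sf affine root} is a function $\alpha+k$ on $Q^\vee\otimes\mathbb{R}$, with $\alpha\in\Phi$ and $k\in\Z$. Its {\sf height} is $\langle\alpha,\rho^\vee\rangle+kh$. The affine roots $\alpha_0,\ldots,\alpha_n$ of height $1$ cut out the fundamental alcove $A_\circ$. We identify each $w$ in the affine Weyl group $\tilde W=W\ltimes Q^\vee$ with the alcove $wA_\circ$.

Let $D^p$ be the region on which all affine roots of height $p$ are positive. Sommers \cite{sommers05} showed that this is a simplex made of $p^n$ alcoves. For $p=h+1$, Shi \cite{shi} showed that the inverses of these alcoves represent the chambers of the {\sf Shi arrangement} $\{\alpha=0,\ \alpha=1:\alpha>0\}$, each exactly once.

Armstrong \cite{armstrong} interpreted the diagonal harmonics of type $A$ by two statistics on $D^{h+1}$, called $\shi$ and $\ish$. He then asked what becomes of this picture for other $p$ and in other types.

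\subsection{The Parking Variety}
Let $G$ be the simply connected complex group with root system $\Phi$, with Borel subgroup $B=TU$ and adjoint quotient $G_{\rm ad}$. Choose lifts $\dot s_i$ of the simple reflections that satisfy the braid relations, and put $c=s_1\cdots s_n$. The {\sf Steinberg section} is the $n$-dimensional affine space
\begin{equation*}
\Sigma=U_{\alpha_1}\dot s_1\cdots U_{\alpha_n}\dot s_n=\Big(\prod_{\alpha>0,\ c^{-1}\alpha<0}U_\alpha\Big)\,\dot c\ \subseteq G.
\end{equation*}

\begin{definition}
The {\sf parking variety} and the {\sf Catalan variety} are
\begin{align*}
\Park(p)&:=\{(g_1,\ldots,g_p,B')\in\Sigma^p\times G/B:\ g_1\cdots g_p\in U_{B'}\},\\
\Cat(p)&:=\{(g_1,\ldots,g_{p+h})\in\Sigma^{p+h}:\ g_1\cdots g_{p+h}=1\},
\end{align*}
where $U_{B'}$ is the unipotent radical of the Borel subgroup $B'$.
\end{definition}

All cohomology has complex coefficients. Suppose that a space $X$ is the pullback of the Springer resolution along a map from a space $X_0$ to the stack of unipotent (or nilpotent) classes. Then $W$ acts on $H^*(X)$, naturally in $X_0$ and compatibly with mixed Hodge structures. The invariant part is $H^*(X_0)$. The sign part is the cohomology of the preimage of the trivial class in $X_0$, with degree and weight raised by $2N$ \cite{borhomacpherson}. In particular, $W$ acts on $H^*(\Park(p))$.

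These varieties have appeared before in another form. Let $\X$ be the variety of tuples $(g,B_0,\ldots,B_p)$, where $g\in G$, consecutive Borel subgroups are in relative position $c$, and $B_p=gB_0g^{-1}$. Let $\tilde\X$ be obtained by adding a Borel subgroup $B'$ with $g\in U_{B'}$. This is Trinh's Steinberg scheme of the braid $c^p$ \cite{trinh}. The next lemma is a variant of the cross-section theorem of He and Lusztig \cite{helusztig}.

\begin{lemma}\label{lem:slice}
Embed $\Sigma^p$ in $\X$ by letting $g=g_1\cdots g_p$ and letting $B_i$ be the conjugate of $B$ by $g_1\cdots g_i$. Then conjugation gives isomorphisms $G_{\rm ad}\times\Sigma^p\cong\X$ and $G_{\rm ad}\times\Park(p)\cong\tilde\X$.
\end{lemma}

\begin{proof}
Since $\Sigma\cong BcB/B$, the locus $B_0=B$ is $\Sigma^p\times B$, with $g=g_1\cdots g_pb$. We can push any $u\in B$ through $\sigma=(g_1,\ldots,g_p)$, one factor at a time, to get $u\sigma=\sigma'u'$ with $\sigma'\in\Sigma^p$ and $u'\in B$. Conjugation by $u$ replaces $b$ by $u'bu^{-1}$. We must show that a unique $u\in B/Z(G)$ makes this element trivial, and that $u$ depends regularly on $(\sigma,b)$.

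The fixed subgroup of $c^p$ in $T$ is $T^c=Z(G)$, so $u\mapsto c^{-p}(u)u^{-1}$ is an isomorphism $T/Z(G)\to T$. This reduces us to the case $u,b\in U$. We then seek a fixed point of the map $f(u)=u'b$. Pushing $u$ through $h$ copies of $\sigma b$ gives $f^h(u)=u''f^h(1)$, where $u''$ comes from pushing $u$ through a certain point of $\Sigma^{ph}$. Pushing is compatible with braid moves, and braid moves turn $(s_1\cdots s_n)^h$ into a word that begins with a reduced word for $w_0$. The factors of that word multiply to $U\dot w_0$, which absorbs $u$. Hence $u''=1$. So $f^h$ is constant, and its value is the unique fixed point of $f$.
\end{proof}

Rotating the word $(s_1\cdots s_n)^p$ does not change $\X$. Hence $\Park(p)$ and its $W$-action do not depend on the choice of $c$ or $\dot c$. We close the introduction by counting points. The result is due to Trinh \cite{trinh} and to Galashin, Lam, Trinh and Williams \cite{GLTW}, who used it to enumerate rational noncrossing parking functions.

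\begin{theorem}\label{th:count}
The $E$-polynomial of $\Park(p)$ is $[p]_q^n$.
\end{theorem}

\begin{proof}
We count $\tilde\X$ over $\mathbb{F}_q$. Fix $B'$. There are $q^{\ell(w)}$ choices of $B_0$ in position $w$ from $B'$. If $B_p$ is in the same position, then $q^{N-\ell(w)}$ elements of $U_{B'}$ carry $B_0$ to $B_p$, and otherwise none do. So $\#\tilde\X=\#(G/B)\,q^N\tr(T_c^p)$, with the trace taken in the regular representation of the Hecke algebra.

The basis element $T_w$ occurs in $T_cT_w$ only for $w=w_0$, which gives $\tr(T_c)=(q-1)^n$. The central element $T_c^h$ acts on each irreducible representation $\chi_q$ by a power $q^{ha_\chi}$. Hence $\chi_q(T_c^p)=q^{pa_\chi}\chi(c^p)=q^{pa_\chi}\chi(c)$, and so $\tr(T_c^p)=(q^p-1)^n$. Thus $\#\tilde\X=\#G_{\rm ad}\cdot[p]_q^n$. Now apply Katz's theorem on polynomial point counts \cite{katz} and Lemma \ref{lem:slice}.
\end{proof}

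\section{Two Gradings}
A point count sees one grading only. In this section we describe a second grading on each side, and we state our results.

\subsection{The {\sf shi} statistic}\label{sec:shi}

\begin{definition}
For $w\in\tilde W$, let $\shi^p(w)$ be the number of affine roots of height strictly between $0$ and $p$ that are negative on $wA_\circ$.
\end{definition}

For $p=h+1$ this is Armstrong's $\shi$. For general $p$ in type $A$ see \cite{GMV}.

Let $\g=\Lie G$. Grade $\gh=\g[z,z^{-1}]$ so that $z$ has degree $h$ and $\g_\alpha z^k$ has degree equal to the height of $\alpha+k$. Let $\Lambda\in\gh_1$ be a sum of root vectors for $\alpha_0,\ldots,\alpha_n$. Let $\s$ be its centralizer and let $\m=[\Lambda,\gh]$. We use the following facts, which go back to Kostant \cite{kostant}. The algebra $\s$ is abelian and consists of semisimple elements. We have $\gh_j=\s_j\oplus\m_j$, with $\dim\m_j=n$ and $\s_0=0$. Finally, $\s_p$ is spanned by a regular semisimple element $\psi$, so that $\ad\psi:\m_j\to\m_{j+p}$ is bijective.

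Put $\n=\gh_{>0}$ and $\n_w=\Ad(\dot w)\n$. The affine roots occurring in $\n_w$ are those that are positive on $wA_\circ$. The element $\psi$ involves all $n+1$ affine roots of height $p$, since otherwise it would be nilpotent. Hence $\psi\in\n_w$ if and only if $w\in D^p$.

Let $I\subseteq G[[z]]$ be the Iwahori subgroup. The {\sf affine Springer fiber} is
\begin{equation*}
\Spr(p):=\{gI\in G((z))/I:\ \psi\in\Ad(g)\Lie I\}.
\end{equation*}
We may replace $\Lie I$ by its pro-nilpotent radical here, because $\psi$ is topologically nilpotent.

\begin{paving}[\cite{sommers97,GKM}]
The intersection $C_w=\Spr(p)\cap I\dot wI/I$ is an affine space of dimension $\shi^p(w)$ if $w\in D^p$, and is empty otherwise.
\end{paving}

The grading gives an action of $\C^\times$ on $\Spr(p)$, with fixed points $\dot wI$ for $w\in D^p$. The equivariant cohomology is free over $H^*_{\C^\times}({\rm pt})=\C[\epsilon]$. Setting $\epsilon=1/h$ turns it into the space $L$ of all functions on the alcoves of $D^p$. The images $L^{(j)}$ of the groups $H^{2j}_{\C^\times}$ form an increasing filtration of $L$, and
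\begin{equation*}
\gr_jL=H^{2j}(\Spr(p)).
\end{equation*}
We will recall in Section \ref{sec:sl2} that $L$ is the module $L_p$, and we will check that each $L^{(j)}$ is a graded subspace. Thus $\gr L_p=\bigoplus\gr_jL_{p,a}$ is bigraded.

\subsection{The weight}
The cohomology of $\Park(p)$ carries Deligne's mixed Hodge structure. Let $H^{j,a}$ be the summand of type $(a,a)$ in Deligne's splitting of $H^{2j}(\Park(p))$. It has weight $2a$. The splitting is compatible with cup products and with $W$.

\begin{definition}
We set
\begin{equation*}
F(p;q,t):=\sum_{j,a}\dim H^{j,a}\ q^{a-j}\,t^{d-j},
\end{equation*}
and we let $F_+(p;q,t)$ be the same sum over the $W$-invariant parts.
\end{definition}

\subsection{The Results}

\begin{assertions}
The following hold for every $W$ and every $p$.
\begin{enumerate}
\item $\Park(p)$ is smooth of dimension $2d$, and its cohomology is the sum of the spaces $H^{j,a}$. Its Betti numbers are given by
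\begin{equation*}
F(p;1,t)=\sum_{w\in D^p}t^{d-\shi^p(w)}.
\end{equation*}
\item $H^{j,a}\cong\gr_jL_{p,a}$ as representations of $W$.
\item $F$ and $F_+$ are symmetric in $q$ and $t$, and
\begin{equation*}
q^dF(p;q,1/q)=[p]_q^n,\qquad q^dF_+(p;q,1/q)=\prod_{i=1}^n\frac{[p+m_i]_q}{[1+m_i]_q}.
\end{equation*}
\item $F(h+1;q,t)$ is the Hilbert series of Gordon's ring, and $F_+(h+1;q,t)$ is the $q,t$-Catalan number of $W$.
\item $F_+(p;q,t)$ is the mixed Hodge polynomial of $\Cat(p)$, in the same normalization.
\end{enumerate}
\end{assertions}

For example, take $G=SL_3$ and $p=4$. The numbers $\dim H^{j,a}$ are then Armstrong's joint distribution of $\shi=j$ and $\ish=a-j$:
\begin{center}
\begin{tabular}{c|cccc}
$j\ \backslash\ a-j$ & 0 & 1 & 2 & 3\\ \hline
0 & 1& & & \\
1 & 2& 1& & \\
2 & 2& 3& 1& \\
3 & 1& 2& 2& 1
\end{tabular}
\end{center}

\begin{status}
Assertions (1)--(3) follow from Theorem \ref{th:main}, Assertion (4) from Theorem \ref{th:gordon}, and Assertion (5) is Corollary \ref{cor:cat}. Here is what was known.
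\begin{enumerate}
\item[(a)] {\bf Type $A$.} Galashin and Lam \cite{galashinlam} computed the mixed Hodge polynomial of the Catalan variety, using the recursions for the homology of torus knots \cite{mellit}. The relation with $L_p$ was conjectured by Gorsky, Oblomkov, Rasmussen and Shende \cite{GORS} and proved by Ma \cite{ma}. See \cite{BHM} for torus links. Carlsson and Oblomkov \cite{carlssonoblomkov} related the homology of $\Spr(h+1)$ to the diagonal coinvariants.
\item[(b)] {\bf The module and the simplex.} Oblomkov and Yun \cite{oblomkovyun} realized $L_p$ in the cohomology of $\Spr(p)$ in all types, with the degree $a$ coming from a perverse filtration. See also \cite{VV}. The bigrading of $\gr L_p$ is theirs.
\item[(c)] {\bf The variety.} Trinh \cite{trinh} conjectured that $\tilde\X/G$ is related to an affine Springer fiber by a ``$P=W$'' phenomenon. Assertion (2) is the resulting identity of bigraded representations for the braids $c^p$. Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY} compared affine Springer fibers with spaces of connections, and conjectured that the Riemann--Hilbert map on these spaces is an isomorphism. Outside of type $A$ we know of no earlier determination of the mixed Hodge numbers of $\Park(p)$.
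\end{enumerate}
\end{status}

The proof has two steps. We first find a ring isomorphism between the cohomologies of $\Park(p)$ and $\Spr(p)$. It is transcendental, so it forgets the weights. We then recover the weights from the Jordan form of a single class and from Theorem \ref{th:count}.

\section{Alcoves and Stokes Matrices}
The family of connections used in this section comes from \cite{BBMY}, which also contains the comparison of cohomology in Theorem \ref{th:family}. We give a direct proof for our $\psi$, in which the alcoves of $D^p$ appear as strata.

\subsection{A Family of Connections}
Let $\LL=\g((z^{-1}))$, and let subscripts such as $\LL_{\le0}$ denote completed sums of graded pieces. Put $\delta=hz\frac{d}{dz}$ and $\partial=\delta+\rho^\vee$, so that $[\partial,\eta]=j\eta$ for $\eta\in\gh_j$. We need the pro-unipotent groups
\begin{equation*}
U^-=\exp\LL_{<0}\quad\text{and}\quad K=\exp\kk,\quad\text{where }\kk=\LL_{\le-p}+\s_{<0}.
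\end{equation*}
For each $\lambda\in\C$, conjugation by $K$ preserves the affine space of operators
\begin{equation*}
\A_\lambda=\lambda\partial+\psi+\LL_{\le0}.
\end{equation*}

\begin{definition}
Let $M$ be the stack of triples $(\lambda,g,\phi)\in\C\times G((z^{-1}))\times\g[z]$ satisfying
\begin{equation*}
g(\lambda\delta+\phi)g^{-1}\in\A_\lambda,
\end{equation*}
modulo $K\times G[z]$. Let $Z$ be defined in the same way with $\phi\in\n$, modulo $K\times I_0$, where $I_0=I\cap G[z]$. We write $M_\lambda$ and $Z_\lambda$ for the fibers over $\lambda$.
\end{definition}

The quotient $K\backslash G((z^{-1}))/G[z]$ classifies $G$-bundles on $\mathbb{P}^1$ with a level structure at $\infty$, and $\lambda\delta+\phi$ is a $\lambda$-connection on such a bundle. So $M$ and $Z$ are algebraic stacks, locally of finite type. The residue $\phi(0)$ gives a map $M\to\g/G$, and $Z$ is the pullback of the Springer resolution $(\Lie U)/B\to\g/G$.

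\begin{lemma}\label{lem:rigid}
Let $\nabla\in\A_\lambda$ and $g\in G((z^{-1}))$. If $\eta\in\LL_{<0}\cap\Ad(g)\g[z]$ commutes with $\nabla$, then $\eta=0$.
\end{lemma}

\begin{proof}
A homogeneous invariant polynomial of positive degree takes $\eta$ to a polynomial in $z$ that vanishes at $\infty$, hence to zero. So $\eta$ is nilpotent. If $\eta\ne0$, its term $\eta_j$ of highest degree is nilpotent too. But the term of degree $j+p$ in $[\nabla,\eta]$ is $[\psi,\eta_j]$, so $\eta_j$ lies in $\s$ and is semisimple. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:smooth}
The map $M\to\Aone\times\g/G$ is smooth of relative dimension $pn$. Hence $Z\to\Aone$ is smooth of relative dimension $pn-n=2d$.
\end{lemma}

\begin{proof}
At a point of $M$ put $\nabla=g(\lambda\delta+\phi)g^{-1}$ and $\pp=\Ad(g)z\g[z]$. Relative deformations are governed by the total complex of
\begin{equation*}
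\ad\nabla:\ [\,\kk\oplus\pp\to\LL\,]\longrightarrow[\,\LL_{\le0}\oplus\pp\to\LL\,].
\end{equation*}
Each bracket computes the cohomology of a vector bundle on $\mathbb{P}^1$. The obstruction space is $\LL/(\LL_{\le0}+\pp+[\nabla,\LL])$. Pair $\LL$ with itself by the constant term of the Killing form. The dual of the obstruction space is then the space in Lemma \ref{lem:rigid}, which is zero. The same lemma rules out infinitesimal automorphisms. So the map is smooth, and its relative dimension is the difference of the two Euler characteristics. This is $\dim\LL_{\le0}/\kk=\sum_{i=0}^{p-1}\dim\m_{-i}=pn$.
\end{proof}

\subsection{One Stratum for Each Alcove}
Represent each point of $\Spr(p)$ by some $g\in G[z,z^{-1}]$. The rule $g\mapsto(0,g,\Ad(g^{-1})\psi)$ defines a map $\Spr(p)\to Z_0$.

\begin{theorem}\label{th:family}
The restriction maps $H^*(Z_1)\leftarrow H^*(Z)\to H^*(\Spr(p))$ are $W$-equivariant ring isomorphisms.
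\end{theorem}

\begin{proof}
All three spaces are pulled back from the Springer resolution in a compatible way, so the maps are equivariant.

The Birkhoff decomposition $G((z^{-1}))=\bigsqcup_wU^-\dot wI_0$ cuts $Z$ into strata $Z^w$. Write $g=u\dot w$ with $u\in U^-$, and put $\phi'=\Ad(\dot w)\phi\in\n_w$. Since $g\delta g^{-1}\in\partial+\LL_{\le0}$, the defining condition becomes
\begin{equation}\label{eq:stratum}
\phi'\equiv\Ad(u^{-1})\psi\pmod{\LL_{\le0}}.
\end{equation}
This does not involve $\lambda$. The stratum $Z^w$ is the space of solutions $(\lambda,Ku,\phi')$, modulo the unipotent group $U^-\cap\dot wI_0\dot w^{-1}$ of dimension $\ell(w)$.

In degree $p$, condition \eqref{eq:stratum} requires $\psi\in\n_w$. So $Z^w$ is empty unless $w\in D^p$, which we now assume. The part of $\phi'$ in degrees $\le0$ is arbitrary and contributes $\ell(w)$ coordinates. Each coset $u^{-1}K$ has a unique representative $\exp(\eta_1+\cdots+\eta_{p-1})$ with $\eta_i\in\m_{-i}$. In degree $p-i$ the condition reads
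\begin{equation*}
[\eta_i,\psi]+(\text{a polynomial in }\eta_1,\ldots,\eta_{i-1})\in\n_w.
\end{equation*}
For $j>0$ we have $\m_j+(\n_w\cap\gh_j)=\gh_j$. Indeed, the annihilator of the left side is $\s_{-j}\cap\n_w$, which is zero by Lemma \ref{lem:rigid} with $\nabla=\psi$. So we may solve for $\eta_1,\eta_2,\ldots$ in turn, and the solutions form an affine space of dimension
\begin{equation*}
\sum_{j=1}^{p-1}\big(n-\dim\gh_j/(\n_w\cap\gh_j)\big)=2d-\shi^p(w).
\end{equation*}
Thus $Z^w$ is smooth over $\Aone$ and has codimension $\shi^p(w)$ in $Z$. Both $Z^w$ and its fibers have the cohomology of a point.

Order the alcoves of $D^p$ by a linear extension of Bruhat order. The union $Z^{\le w}$ of the strata up to $w$ is open. The group $H^*(Z^{\le w},Z^{<w})$ is spanned by the Thom class of $Z^w$, which restricts to the Thom class of $Z_1^w$. By the five lemma, the first map is an isomorphism.

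The union of the cells of $\Spr(p)$ up to $C_w$ is closed, and it maps into $Z^{\le w}$. In this union the preimage of $Z^w$ is the single point $\dot wI$, where two opposite Schubert cells meet. The dimension of $C_w$ equals the codimension of $Z^w$. Hence the Thom class pulls back to a positive multiple of the generator of $H^*_c(C_w)$. By the five lemma again, the second map is an isomorphism.
\end{proof}

\subsection{Monodromy}
The group $K$ acts simply transitively on $\A_1$. Indeed, a term of degree $-i\le 0$ in $\nabla-\partial-\psi$ is removed by conjugating with $\exp(\eta'+\eta'')$, for unique $\eta'\in\m_{-p-i}$ and $\eta''\in\s_{-i}$, since this changes that term by $[\eta',\psi]+i\eta''$. The stabilizer of $\partial+\psi$ is trivial because $\ad(\partial+\psi)$ is injective on the completions of both $\m$ and $\s$. Hence
\begin{equation*}
M_1=\{g\in G((z^{-1}))/G[z]:\ g^{-1}(\partial+\psi)g\in\delta+\g[z]\}.
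\end{equation*}
This is closed in Kashiwara's thick Grassmannian \cite{kashiwara}, which is a separated scheme. By Lemma \ref{lem:smooth}, $M_1$ is a complex manifold of dimension $pn$.

Let $\psi_1\in\g$ be the value of $\psi$ at $z=1$. Its centralizer is a maximal torus $T'$, with root system $\Phi'$. The operator $\partial+\psi$ has the fundamental solution
\begin{equation*}
Y_0(z)=z^{-\rho^\vee/h}\exp(-\psi_1z^\nu/p).
\end{equation*}
Put $\zeta=e^{2\pi i/h}$ and $\mu=\exp(2\pi i\rho^\vee/h)$. Then $\Ad(\mu)\psi_1=\zeta^p\psi_1$, and so $Y_0(e^{2\pi i}z)=Y_0(z)\mu^{-1}$. A direction $\arg z=\vartheta\in\mathbb{R}$ is {\sf singular} if $\beta(\psi_1)e^{i\nu\vartheta}>0$ for some $\beta\in\Phi'$. Its {\sf Stokes group} is the product of the root subgroups $U_\beta$ for these $\beta$. A {\sf marked germ} is a pair $(\phi,g)$, with $\phi\in\LL$ convergent and $g\in G((z^{-1}))$, such that $g(\delta+\phi)g^{-1}=\partial+\psi$.

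\begin{stokes}[see \cite{boalch,boalchyamakawa}]
On each sector between consecutive singular directions, a marked germ has a canonical solution asymptotic to $g^{-1}Y_0$. It depends holomorphically on parameters. The solution on the next sector is obtained by right multiplication by an element of the Stokes group, called a {\sf Stokes factor}. Solutions $Y,Y'$ one full turn apart satisfy $Y'(e^{2\pi i}z)=Y(z)\mu^{-1}$. The Stokes factors in one full turn give a bijection from marked germs, up to convergent meromorphic gauge transformations, onto the product of the Stokes groups in that turn.
\end{stokes}

The paper \cite{boalch} treats unramified connections with regular semisimple leading term. Our case reduces to that one by substituting $z=\tau^{2h}$, conjugating by $\tau^{2\rho^\vee}$, and taking invariants under the deck group. Steinberg sections were found in Stokes data of Coxeter type by Guest and Ho \cite{guestho}.

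\begin{theorem}\label{th:RH}
There is an analytic isomorphism $Z_1\cong\Park(p)$ that is $W$-equivariant on cohomology.
\end{theorem}

\begin{proof}
The order of $\mu$ is $h$ or $2h$, and the second case occurs only for even $h$. So some power $\dot c$ of $\mu$ satisfies $\dot c^{\,p}=\mu$, and then $\Ad(\dot c)\psi_1=\zeta\psi_1$. The class $c$ of $\dot c$ in the Weyl group of $T'$ has a regular $\zeta$-eigenvector, so it is conjugate to a Coxeter element.

Fix a generic direction $\vartheta_0$. Call $\beta\in\Phi'$ positive if $\beta(\psi_1)e^{i\nu\vartheta_0}$ has argument in $(-\pi,0)$, and let $R$ be the set of roots for which this argument lies in $(-2\pi/h,0)$. Applying $c$ lowers the argument by $2\pi/h$. Hence $R=\{\beta>0:c^{-1}\beta<0\}$ and $\#R=\#\Phi/h=n$. So $c$ has length $n$. As it fixes no nonzero vector, it is a product of the $n$ simple reflections. We may therefore take $\Sigma=U_R\,\dot c$, where $U_R=\prod_{\beta\in R}U_\beta$.

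Divide the turn $(\vartheta_0,\vartheta_0+2\pi)$ into $p$ equal arcs, numbered from $0$. The roots that occur in the $k$th arc form the set $c^kR$. So the Stokes factors of this arc multiply to $\dot c^{\,k}u_k\dot c^{-k}$ with $u_k\in U_R$, and they are determined by $u_k$. Setting $g_{k+1}=u_k\dot c$ identifies the product of the Stokes groups with $\Sigma^p$. If $S$ is the ordered product of all the Stokes factors, then
\begin{equation*}
S\mu=g_1\cdots g_p.
\end{equation*}
Hence the canonical solution $Y$ at $\vartheta_0$ satisfies $Y(e^{2\pi i}z)=Y(z)(g_1\cdots g_p)^{-1}$. We have obtained a holomorphic map $M_1\to\Sigma^p$.

Let $\Omega\subseteq\g$ consist of those $\eta$ for which all eigenvalues of $\ad\eta$ have real part in $(-h/2,h/2)$. The map $E(\eta)=\exp(2\pi i\eta/h)$ is an open embedding of $\Omega$ in $G$. If $\phi(0)\in\Omega$, then the singularity at $0$ is non-resonant. Thus $Y=P(z)z^{-\phi(0)/h}C$, where $P:\C\to G$ is holomorphic, $P(0)=1$, and $C\in G$ depends holomorphically on parameters. It follows that
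\begin{equation}\label{eq:mono}
g_1\cdots g_p=C^{-1}E(\phi(0))\,C.
\end{equation}

We claim that our map is a bijection from $\{\phi(0)\in\Omega\}$ to $\{g_1\cdots g_p\in E(\Omega)\}$. Suppose that $g_1\cdots g_p=E(\eta)$ with $\eta\in\Omega$. Take a marked germ with these Stokes factors, and glue it to the connection $\delta+\eta$ on $\C$ by matching $Y$ with $z^{-\eta/h}$. The resulting bundle and connection on $\mathbb{P}^1$ are algebraic, and the bundle is trivial over $\Aone$. This gives a preimage. Any two preimages are related by the gauge transformation that matches their solutions $Y$. It is holomorphic on $\C$ by non-resonance. It is meromorphic at $\infty$ and respects the markings by the Malgrange--Sibuya Theorem. So it lies in $G[z]$, and the claim follows.

A holomorphic bijection of complex manifolds is biholomorphic. By \eqref{eq:mono}, ours is compatible with the isomorphism $E:\Omega/G\to E(\Omega)/G$. This isomorphism identifies the nilpotent and unipotent Springer resolutions. Pulling them back gives the theorem.
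\end{proof}

\section{Recovering the Weights}
We now have a $W$-equivariant ring isomorphism
\begin{equation}\label{eq:iso}
H^*(\Park(p))\cong H^*(\Spr(p))=\gr L.
\end{equation}
It matches the Chern classes of the line bundles attached to characters of $T$, since these come from $(\Lie U)/B$. It remains to locate the spaces $H^{j,a}$ on the right side.

\subsection{An $\mathfrak{sl}_2$-triple}\label{sec:sl2}
The equivariant Chern class attached to $\xi\in V^*$ acts on $L$ as multiplication by the function $w\mapsto\xi(w^{-1}(\rho^\vee/h))$. We denote this operator by $\xi$, and we use the same formula for affine-linear $\xi$. Lusztig extended the Springer action on $H^*(\Spr(p))$ to an action of $\tilde W$. We need two facts about it.

\begin{oy}[{\cite[Section 3.3]{oblomkovyun}}]
The action of $\tilde W$ lifts to a degree-preserving $\C[\epsilon]$-linear action on $H^*_{\C^\times}(\Spr(p))$, which fixes $1$. On $L$ it satisfies
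\begin{equation*}
s_i\,\xi-s_i(\xi)\,s_i=\nu\langle\xi,\alpha_i^\vee\rangle\qquad(0\le i\le n).
\end{equation*}
\end{oy}

Their torus is attached to the point $\nu\rho^\vee$. This is conjugate to our point $\rho^\vee/h$ under the extended affine Weyl group.

\begin{yun}[\cite{yun}]
The action of $\C[Q^\vee]^W$ on $H^*(\Spr(p))$ factors through the action of $\pi_0$, the component group of the centralizer of $\psi$ in $G((z))$, by way of the natural map $Q^\vee\to\pi_0$.
\end{yun}

For our $\psi$ the group $\pi_0$ is $(T')^c=Z(G)$, which acts trivially on $\Spr(p)$. So $\C[Q^\vee]^W$ acts on $\gr L$ by evaluation at the identity of the dual torus.

\begin{theorem}\label{th:sl2}
The space $L$ is a module for the rational Cherednik algebra, isomorphic to $L_p$. The operators $x_\xi,\ y_v,\ \be,\ \bff,\ \bh$ have filtration degrees at most $1,\ 0,\ 1,\ -1,\ 0$. On $\gr L$ the operator $x_\xi$ becomes the Chern class $\xi$, and $\be$ becomes cup product with a class $e\in H^2$. This class is pulled back from the affine Grassmannian and does not depend on $p$.
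\end{theorem}

\begin{proof}
By Yun's Theorem the translations $t_v$, for $v\in Q^\vee$, act unipotently on $L$. Put $y_v=\log t_v$. We now use the standard passage from the trigonometric to the rational algebra (cf.\ \cite{cherednik,VV}). The relations of Oblomkov and Yun define the trigonometric Cherednik algebra. It acts faithfully on $\C[Q^\vee]$ by
\begin{equation*}
\xi=\partial_\xi-\nu\sum_{\alpha>0}\frac{\langle\xi,\alpha^\vee\rangle}{1-t_{-\alpha^\vee}}(1-s_\alpha)+\nu\langle\xi,\rho^\vee\rangle,
\end{equation*}
and this remains true after we allow power series in $y$. Let $b(y)$ be the power series $(1-e^{-y})^{-1}-y^{-1}$, and define
\begin{equation*}
x_\xi=\xi-r_\xi,\qquad r_\xi=\nu\sum_{\alpha>0}\langle\xi,\alpha^\vee\rangle\,b(y_{\alpha^\vee})\,s_\alpha.
\end{equation*}
Then $x_\xi$ is the Dunkl operator \eqref{eq:dunkl} minus $\nu\sum\langle\xi,\alpha^\vee\rangle(b(y_{\alpha^\vee})-\frac12)$. Since $b-\frac12$ is odd, this correction is the derivative of a $W$-invariant power series, and a conjugation removes it. Hence $x$, $y$ and $W$ satisfy the relations of the rational Cherednik algebra on $L$.

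The vector $1\in L$ is $W$-invariant and is killed by $y$. It generates $L$, because the points $w^{-1}(\rho^\vee/h)$ are distinct. So $L_p$ is a quotient of $L$. Both have dimension $p^n$, so $L\cong L_p$.

The operators $y_v$ and $r_\xi$ preserve the filtration, which proves the claims about $x$ and $y$. The operator $\bff$ acts as an element of $\C[Q^\vee]$ that vanishes at the identity, and by averaging we may take this element to be $W$-invariant. By Yun's Theorem it is zero on $\gr L$. So $\bff$ has degree at most $-1$.

Finally, in an orthonormal basis we have
\begin{equation*}
2\be=\sum\xi_i^2-\sum(\xi_ir_i+r_i\xi_i)+\sum r_i^2.
\end{equation*}
The last sum has degree at most $0$. On $\gr L$ the translations commute with Chern classes, and $s_\alpha$ anticommutes with the Chern class $\alpha$. The degree $1$ symbol of the middle sum is a linear combination of the operators $b(y_{\alpha^\vee})(\alpha s_\alpha+s_\alpha\alpha)$, so it is zero. The first sum is an equivariant characteristic class of the tautological $G$-bundle on the affine Grassmannian. That bundle is topologically trivial, since based loops in a maximal compact subgroup give a section. So the first sum is $\epsilon$ times a class in $H^2_{\C^\times}$ of the affine Grassmannian. This proves the claims about $\be$, and the claim about $\bh=[\be,\bff]$ follows.
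\end{proof}

Thus each $L^{(j)}$ is a graded subspace of $L_p$. Moreover, cup product with $e$ belongs to an $\mathfrak{sl}_2$-triple on $\gr L$ whose neutral element acts on $\gr L_{p,a}$ by $a-d$.

\subsection{A Second Moment}
The following piece of linear algebra lets the point count determine the weights.

\begin{lemma}\label{lem:moment}
Let $(e,\bh,f)$ be an $\mathfrak{sl}_2$-triple on a finite-dimensional space $H$. Let $\bh'$ be a semisimple operator with $[\bh',e]=2e$, having the same multiset of eigenvalues as $\bh$. Then for each $k$, the sum of the eigenspaces with eigenvalue at least $k$ is the same for $\bh'$ as for $\bh$.
\end{lemma}

\begin{proof}
Choose a Jordan basis for $e$ consisting of eigenvectors of $\bh'$. On a string of length $l$ the eigenvalues are $\gamma-l+1,\gamma-l+3,\ldots,\gamma+l-1$ for some real $\gamma$. Summing over strings gives
\begin{equation*}
\tr(\bh'^2)=\sum\Big(l\gamma^2+\frac{l^3-l}{3}\Big),\qquad\text{while}\qquad\tr(\bh^2)=\sum\frac{l^3-l}{3}.
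\end{equation*}
The two traces are equal, so every $\gamma$ is zero. For both operators, the subspace in question is therefore $\sum_{i-r\ge k}\operatorname{im}e^i\cap\ker e^{r+1}$.
\end{proof}

We can now prove our main theorem.

\begin{theorem}\label{th:main}
For every irreducible Weyl group and every $p>1$ coprime to $h$, the variety $\Park(p)$ is smooth of dimension $2d$, and $H^*(\Park(p))=\bigoplus H^{j,a}$. The isomorphism \eqref{eq:iso} carries the Hodge filtration $\bigoplus_{a'\ge a}H^{j,a'}$ onto $\bigoplus_{a'\ge a}\gr_jL_{p,a'}$. In particular,
\begin{equation*}
H^{j,a}\cong\gr_jL_{p,a}
\end{equation*}
as representations of $W$.
\end{theorem}

\begin{proof}
Smoothness follows from Lemma \ref{lem:smooth} and Theorem \ref{th:RH}. By \eqref{eq:iso} there is no odd cohomology, so nothing cancels in the $E$-polynomial. Theorem \ref{th:count} and Poincar\'e duality then show that only types $(a,a)$ occur, and that
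\begin{equation}\label{eq:weights}
\sum_{j,a}\dim H^{j,a}\,q^a=[p]_q^n.
\end{equation}

Since the variety is smooth, $H^2=H^{1,1}\oplus H^{1,2}$. The Chern classes $\xi$ lie in $H^{1,1}$. They span a copy of $V^*$, because $\Spr(p)$ contains the Schubert lines of $s_1,\ldots,s_n$. By \eqref{eq:weights} we have $\dim H^{1,1}\le n$, so $H^{1,1}=V^*$. The class $e$ is $W$-invariant, and therefore $e\in H^{1,2}$.

Let $\bh'$ act on $H^{j,a}$ by $a-d$. We have just shown that $[\bh',e]=2e$. By \eqref{eq:char} and \eqref{eq:weights}, the operators $\bh'$ and $\bh$ have the same eigenvalues. Now apply Lemma \ref{lem:moment}.
\end{proof}

Assertion (1) follows from this and the Paving Theorem. The specializations in Assertion (3) follow from \eqref{eq:char}, using Solomon's formula for the invariant part. For $a\le d$ the operator $e^{d-a}$ maps $H^{j,a}$ isomorphically onto $H^{j+d-a,\,2d-a}$, and this exchanges the exponents of $q$ and $t$. Symmetries of this kind are known as curious Lefschetz theorems; compare \cite{galashinlam,GHM}.

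\subsection{Gordon's Ring}
Now let $p=h+1$, so that $d=N$ and $\psi=z\Lambda$. The transposes of $x$ and $y$ make $H_*(\Spr(p))=(\gr L)^*$ a module over the polynomial ring $\C[x,y]$. The flag variety $G/B=G[[z]]/I$ is a union of cells of $\Spr(p)$, and its class $\sigma\in H_{2N}$ spans the sign representation. The family in the next proof is of the kind used in \cite{boixedalosev,GKO}.

\begin{lemma}\label{lem:top}
We have $H_*(\Spr(h+1))=\C[x]\cdot H_{2N}(\Spr(h+1))$.
\end{lemma}

\begin{proof}
By the Paving Theorem we may use Chow groups $A_*$ with complex coefficients. Choose a $G[[z]]$-stable projective subvariety $Y\subseteq G((z))/I$ containing $\Spr(p)$. Let $\mathbf{G}\supseteq\mathbf{I}$ and $\mathbf{g}\supseteq\mathbf{i}$ be the reductions of $G[[z]]\supseteq I$ and of their Lie algebras modulo a large power of $z$. Put
\begin{equation*}
\Y=\{(\eta,gI)\in\mathbf{g}\times Y:\ z\eta\in\Ad(g)\Lie I\}.
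\end{equation*}
The fiber over $\Lambda$ is $\Spr(p)$. The refined Gysin map at $\Lambda$ \cite[Chapters 6 and 8]{fulton} gives a $\C[x]$-linear map ${\rm sp}:A_*^{\mathbf{G}}(\Y)\to A_*(\Spr(p))$.

Let $l$ be the number of affine roots $\alpha+k$ with $k\ge1$ that are negative on $wA_\circ$. The $\mathbf{G}$-orbit of $\dot wI$ has dimension $N+l$, and over it $\Y$ is a vector bundle of rank $\dim\mathbf{g}-l$. The stabilizer of $\dot wI$ is connected and solvable with maximal torus $T$. So the equivariant Chow group of this piece of $\Y$ is generated over $\C[x]$ by its fundamental class, which has dimension $\dim\mathbf{g}+N$. Hence the image of ${\rm sp}$ lies in $\C[x]\cdot A_N(\Spr(p))$.

It remains to see that ${\rm sp}$ is onto. For $w\in D^p$, let $\Y_w$ be the closure of the part of $\Y$ that lies over $\mathbf{i}\times I\dot wI/I$. That part is a vector bundle over the Schubert cell. Its corank in $\mathbf{i}$ is the number of affine roots of height at least $h$ that are negative on $wA_\circ$. So $\dim\Y_w=\dim\mathbf{i}+\shi^p(w)$. By the Paving Theorem, the refined restriction $\kappa_w$ of $[\Y_w]$ to $\Lambda\in\mathbf{i}$ is a positive multiple of $[\overline{C_w}]$, plus classes supported on smaller Schubert cells. Thus the $\kappa_w$ form a basis.

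Now push forward $[\mathbf{G}\times^{\mathbf{I}}\Y_w]$ to $\Y$. The element $\Lambda(0)$ is regular nilpotent. So the fiber of the Grothendieck map $\mathbf{G}\times^{\mathbf{I}}\mathbf{i}\to\mathbf{g}$ over $\Lambda$ is the single point $(1,\Lambda)$, with multiplicity $\#W$. Gysin maps commute with proper pushforward, so ${\rm sp}$ sends our class to $\#W\cdot\kappa_w$.
\end{proof}

\begin{theorem}\label{th:gordon}
For $p=h+1$, the component of $R_W$ with $x$-degree $i$ and $y$-degree $k$ is isomorphic to $(H^{N-i,\,N-i+k})^*\otimes{\rm sign}$ as a representation of $W$.
\end{theorem}

\begin{proof}
The number $\shi^p(w)$ counts the parallel classes of hyperplanes that separate $wA_\circ$ from $A_\circ$. So $\shi^p(w)=\shi^p(w^{-1})$, as in \cite{armstrong}. A Shi chamber with $\shi^p=N$ avoids every strip $0<\alpha<1$, so it is determined by the Weyl chamber containing it. Shi's theorem now gives $\dim H_{2N}(\Spr(p))\le\#W$.

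The space $\C[x]\sigma=H_*(G/B)$ has dimension $\#W$. The group $SL_2$ fixes $\sigma$, because the sign representation occurs only once, and its Weyl element exchanges $x$ and $y$ up to sign. So $\C[y]\sigma\subseteq H_{2N}$ also has dimension $\#W$, and it equals $H_{2N}$. By Lemma \ref{lem:top} we get $H_*(\Spr(p))=\C[x,y]\sigma$.

The dual space $L^*$ is a module through the anti-automorphism $x\mapsto x$, $y\mapsto-y$, $w\mapsto w^{-1}$. It is simple, and $(L_{p,2d})^*$ is an invariant line killed by $y$. So $L^*\cong L_p$. We have shown that the associated graded module of the dual filtration is generated by the sign vector. Hence the dual filtration is the one obtained by applying polynomials of bounded $x$-degree to that vector. On an eigenspace of $\bh$, the $x$-degree of a monomial determines its total degree, and conversely. So this filtration and Gordon's have the same bigraded quotient. Finally, a monomial of bidegree $(i,k)$ sends $\sigma$ into $(\gr_{N-i}L_{p,N-i+k})^*$, and we apply Theorem \ref{th:main}.
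\end{proof}

\section{Catalan Varieties and Torus Braids}
We end with two applications and with the questions that remain.

\subsection{Catalan Varieties}
The next result extends the theorem of Galashin and Lam to all Weyl groups.

\begin{corollary}\label{cor:cat}
The cohomology of $\Cat(p)$ is even, only types $(a,a)$ occur in it, and the part of $H^{2j}(\Cat(p))$ of type $(a,a)$ has the same dimension as $(H^{j,a})^W$.
\end{corollary}

\begin{proof}
The sign part of $H^*(\Park(p+h))$ is $H^*(\Cat(p))$, with $j$ and $a$ both raised by $N$. The element of $\s_{p+h}$ is $z\psi$. Its residue vanishes exactly on the image $X_0$ of $\Spr(p)$ in the affine Grassmannian. So the sign part of $H^*(\Spr(p+h))$ is $H^*(X_0)=H^*(\Spr(p))^W$, with $j$ raised by $N$. This identification commutes with $e$. By Theorem \ref{th:main}, the bigraded dimensions on both sides are determined by the graded Jordan form of $e$, because every string is centered at $a=d$. Replacing $p$ by $p+h$ raises $d$ by $N$, and the result follows.
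\end{proof}

For example, the $q,t$-Catalan number of type $B_2$ is $q^4+q^3t+q^2t^2+qt^3+t^4+qt$ \cite{stump}. So the variety of $9$-tuples with product $1$ in the Steinberg section of $Sp_4$ has Betti numbers $1,1,1,2,1$ in degrees $0,2,4,6,8$. Its $H^6$ has weights $8$ and $12$.

\subsection{Khovanov--Rozansky Homology}
The {\sf Khovanov--Rozansky homology} of a braid of type $W$ is the triply graded space obtained from its Rouquier complex of Soergel bimodules by taking Hochschild homology and then homology. Trinh \cite{trinh} proved the following for positive braids, up to duality and an affine change of the three gradings. The part in Hochschild degree $i$ is the multiplicity space of $\bigwedge^iV$ in the weight-graded $G$-equivariant Borel--Moore homology of the Steinberg scheme. For $c^p$ that scheme is $\tilde\X$. So Lemma \ref{lem:slice}, Poincar\'e duality and Theorems \ref{th:main} and \ref{th:gordon} give the analogue of the conjecture of \cite{GORS} in every type.

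\begin{corollary}
In the same sense, the Khovanov--Rozansky homology of the braid $c^p$ is
\begin{equation*}
\bigoplus_{i=0}^n\Hom_W\big({\textstyle\bigwedge^i}V,\ \gr L_p\big).
\end{equation*}
For $p=h+1$ we may replace $\gr L_p$ by $R_W\otimes{\rm sign}$.
\end{corollary}

\subsection{The Perverse Filtration}
We have identified the Hodge filtration and the graded pieces of the weight filtration. We have not shown that \eqref{eq:iso} carries the weight filtration itself to the filtration by $\bigoplus_{a'\le a}\gr L_{p,a'}$, which would be the full $P=W$ statement.

The usual approach to that statement uses tautological classes, and these do not suffice here. Take type $D_4$ with $p=7$, and let $\alpha_2$ be the central node. The cells of the image $X_0$ of $\Spr(7)$ in the affine Grassmannian correspond to dominant Shi chambers. The chamber on which exactly the positive roots $\alpha_1,\alpha_2,\alpha_3,\alpha_1+\alpha_2$ are less than $1$ has $\shi^7=8$, and no nontrivial diagram automorphism fixes it. So $H^{16}(X_0)$ contains the sign character of the triality group. The cohomology of the affine Grassmannian has generators in degrees $2,6,6,10$, and it first contains that character in degree $18$.

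\subsection{The {\sf ish} statistic}
Assertions (1) and (3) show that $F(p;q,t)$ has the properties that Armstrong asked of a generating function on $D^p$, with $\shi^p$ as one statistic. They also say what the other statistic must measure: $\shi^p+\ish$ is half the weight of a cohomology class on the parking variety. They do not give an elementary rule for computing it from an alcove.

\begin{problem}
Find a combinatorial statistic $\ish$ on $D^p$, defined in the same way for all Weyl groups, such that $F(p;q,t)=\sum_{w\in D^p}q^{\ish(w)}t^{d-\shi^p(w)}$.
\end{problem}

\end{document}
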